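\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\newcommand{\iprod}[2]{\langle #1,#2 \rangle}
\DeclareMathOperator{\im}{Im}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}
\title{Rigidity of Integrable Minkowski Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Birkhoff conjecture for billiards in normed planes, where both the table $K$ and the body $T$ that defines the geometry are unknown. We show that if such a billiard is integrable near the boundary, then $K$ and $T$ are both real-analytic, and that all such pairs lie in countably many finite-dimensional families. No symmetry and no closeness to an ellipse are assumed. Hence the conjecture holds for every smooth non-analytic norm and for a generic analytic norm: in these geometries no table is integrable. We show moreover that a symmetric configuration which has dual pairs of convex caustics with rotation numbers tending to $1/2$ consists either of two ellipses, or of a body and a dilate of its polar.
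\end{abstract}

\section{Introduction and Main Results}\label{sec:Int}

The billiard in an ellipse is integrable: confocal ellipses fill a neighbourhood of the boundary, and each of them is a caustic. The Birkhoff conjecture says that no other convex table has this property. A proof for smooth Euclidean tables of positive curvature appeared recently in the preprints~\cite{OA1,OA2}.

The same question can be asked for the {\it Minkowski billiards} of Gutkin and Tabachnikov~\cite{GT}. Such a billiard is given by two convex bodies $K\subset\R^2_q$ and $T\subset\R^2_p$. The first is the table, and the support function $h_T$ of the second measures length. The two bodies play symmetric roles. Artstein-Avidan, Florentin, Ostrover and Rosen~\cite{AFOR} studied the effect of this duality on convex caustics, and pointed out how little of the Euclidean theory of caustics is known for other norms. If $K$ and $T$ are ellipses, a linear change of coordinates turns the system into an elliptic billiard, and the Birkhoff conjecture in this setting says that there are no other integrable pairs. The new feature is that the geometry is itself unknown. A priori, whatever obstructs integrability in $K$ could be cancelled by a suitable choice of $T$. Our aim is to show that there is room for at most finitely many parameters of such cancellation.

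\begin{definition}
A ``regular configuration'' is a pair $(K,T)$ of planar convex bodies whose support functions are of class $C^8$ and satisfy $h+h''>0$. It is ``symmetric'' if $K=-K$ and $T=-T$.
\end{definition}

\begin{definition}[{\bf Integrability}]\label{def:int}
A regular configuration is ``integrable near the boundary'' if every sufficiently short counter-clockwise chord of $K$ lies on an invariant circle of the billiard map. It is ``rationally integrable'' if there is $n_*$ such that, for all $n\ge n_*$ and $m\in\{1,2\}$, every point of $\partial K$ is a vertex of a closed trajectory with $n$ reflections and winding number $m$. Multiply covered trajectories are allowed.
\end{definition}

The first property holds, for instance, when convex caustics foliate a neighbourhood of $\partial K$ in $K$. It implies the second (Lemma~\ref{lem:const} below). Our main result is the following.

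\begin{theorem}\label{thm:main}
Let $(K,T)$ be a regular configuration which is integrable near the boundary, or merely rationally integrable. Then $\partial K$ and $\partial T$ are real-analytic. Moreover, with respect to the Hausdorff metric, the set of all such configurations is a countable union of Lipschitz images of bounded subsets of finite-dimensional Euclidean spaces.
\end{theorem}

Call $T$ {\it exceptional} if $(K,T)$ is a rationally integrable regular configuration for at least one table $K$. The Birkhoff conjecture holds in the geometry of every non-exceptional $T$, since there is no integrable table in it.

\begin{corollary}\label{cor:generic}
A body whose boundary is not real-analytic is not exceptional. Moreover, if $E$ is any infinite-dimensional Banach space continuously embedded in $C^8(S^1)$, then the support functions of exceptional bodies form a meagre subset of $E$.
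\end{corollary}

One may take for $E$ the real $\pi$-periodic functions with a bounded holomorphic extension to a given strip. Thus a generic analytic norm has no integrable table either.

\begin{remark}\label{rmk:sym}{\rm
For symmetric configurations Theorem~\ref{thm:main} needs only winding number $m=1$, that is, only the rational caustics of rotation number $1/n$ used in~\cite{ADK}, for large $n$. See the end of Section~\ref{sec:analytic}.}
\end{remark}

\begin{remark}{\rm
The square of the symplectic billiard map in $K$ is the Minkowski billiard map for which $T$ is $K$ rotated by a right angle (see~\cite{AT,ACT} and Section~\ref{sec:dyn}). Hence symplectic billiard tables of the above regularity which are integrable near the boundary are real-analytic, and lie in countably many finite-dimensional families.}
\end{remark}

Theorem~\ref{thm:main} falls short of the full conjecture, since we do not prove that the finite-dimensional families contain only ellipses. Our second result does single out ellipses, for every norm, from a hypothesis at the opposite end of the range of rotation numbers. Following~\cite{AFOR}, convex caustics $C\subset K$ and $C'\subset T$ are {\it dual} if a trajectory in $K$ is tangent to $C$ exactly when the corresponding trajectory in $T$ is tangent to $C'$.

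\begin{theorem}\label{thm:dual}
Let $K$ and $T$ be origin-symmetric convex bodies with $C^2$ boundaries of positive curvature. Suppose that there is a sequence of dual pairs of convex caustics whose rotation numbers tend to $1/2$. Then either $T$ is a dilate of the polar body $K^\circ$, or both $K$ and $T$ are ellipses.
\end{theorem}

When $T$ is the Euclidean disk, every convex caustic has a convex dual by the main theorem of~\cite{AFOR}. In that case Theorem~\ref{thm:dual} is the centrally symmetric case of a theorem of Innami~\cite{In} (see also~\cite{AB}).

\medskip
\noindent{\bf Notations:} We write $n_K(q)$ for the outer unit normal, $J$ for the counter-clockwise rotation by $\pi/2$, and ${\bf e}(\psi)=(\cos\psi,\sin\psi)$. The Fourier coefficients of a $2\pi$-periodic function are $\widehat w(k)=\frac1{2\pi}\int_0^{2\pi}w(x)e^{-ikx}dx$. For a pair $u=(u_0,u_1)$, the index of $u_j$ is read modulo $2$, and $|u|=\max(|u_0|,|u_1|)$. Finally, $S(\tau)=\{x\in\C:|\im x|\le\tau\}$.

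\medskip
\noindent{\bf Organization of the paper:} Section~\ref{sec:prelim} reviews earlier work and encodes a configuration by a pair of periodic functions. In Section~\ref{sec:analytic} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:generic}. In Section~\ref{sec:dual}, which is independent of Section~\ref{sec:analytic}, we prove Theorem~\ref{thm:dual}.

\section{Preliminaries and Background}\label{sec:prelim}

\subsection{Earlier Work}

The Birkhoff conjecture first appeared in print in a paper of Poritsky~\cite{Po}. Lazutkin~\cite{La} showed that every sufficiently smooth Euclidean table of positive curvature has a Cantor family of caustics near its boundary, so the issue is whether the gaps of this family can close. Bialy~\cite{Bi} proved that only the disk has its entire phase cylinder foliated by invariant circles. Local versions of the conjecture were proved by Avila, De Simoi and Kaloshin~\cite{ADK} and by Kaloshin and Sorrentino~\cite{KS}, and a version for centrally symmetric tables by Bialy and Mironov~\cite{BM}.

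Much less is known for other norms. Bialy and Tsodikovich~\cite{BT} treated tables with rotational symmetry (see also Bialy's section of~\cite{Op}). For symplectic billiards there are rigidity theorems under total integrability~\cite{BB}, under central symmetry together with a foliation that reaches the $4$-periodic orbits~\cite{BBN}, and near ellipses~\cite{Ts}. We know of no earlier result on arbitrary pairs $(K,T)$ that uses only a thin collar of the boundary.

The work closest to ours is the first step of~\cite{OA1,OA2}, which shows that an integrable $C^\infty$ Euclidean table is analytic. We take from there the idea of describing the curve in the Lazutkin coordinate, and of reading its $n$-th Fourier mode from the action of $n$-periodic chains. That idea has perturbative ancestors in~\cite{RR,ADK}. Two things are different here. First, the resonance $1/n$ sees only the {\it difference} of the $n$-th modes of $K$ and $T$, so the two bodies can indeed cancel each other in it to leading order. We recover the sum from the resonance $2/n$. Second, the Newton scheme of~\cite{OA1,OA2} is replaced by a direct a priori estimate. This estimate works in finite smoothness, and also gives finite-dimensionality.

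\subsection{The $(K,T)$-Billiard Dynamics}\label{sec:dyn}

We use the conventions of~\cite{AFOR}. The point $q$ crosses $K$ in the direction $-n_T(p)$, then $p$ crosses $T$ in the direction $n_K(q)$, and so on. Put $\Omega_0=K$ and $\Omega_1=JT$, and parametrize $\partial\Omega_i$ by the angle of its counter-clockwise tangent:
\[
\gamma_i'(\psi)=\rho_i(\psi)\,{\bf e}(\psi).
\]
For a regular configuration the radii of curvature $\rho_i$ are positive and of class $C^6$. List the successive points $q$ and $Jp$ of a trajectory alternately, as $\gamma_j(\psi_j)$. The two halves of the reflection law then take the same form:
\begin{equation}\label{eq:law}
\gamma_{j+1}(\psi_{j+1})-\gamma_{j-1}(\psi_{j-1})\in\R_{>0}\,{\bf e}(\psi_j),\qquad 0<\psi_{j+1}-\psi_j<\pi .
\end{equation}
If $\Omega_0=\Omega_1$, this is the symplectic billiard. A trajectory is closed with $n$ reflections and winding number $m$ if $\psi_{j+2n}=\psi_j+2\pi m$.

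The billiard map $(\psi_0,\psi_1)\mapsto(\psi_2,\psi_3)$ is an area-preserving monotone twist map~\cite{GT,AFOR}. By an invariant circle we always mean a non-contractible one. Birkhoff's theorem says that each of them is a graph over $\psi_0$ (see Section~1.3 of~\cite{Si}).

\subsection{The Lazutkin Coordinate and the Action}\label{sec:action}

Dilations and translations of the bodies do not affect~\eqref{eq:law}. Dilate $K$ so that $\int_0^{2\pi}(\rho_0\rho_1)^{1/3}d\psi=2\pi$, and let $\psi=\varphi(x)$ be the inverse of $x=\int_0^\psi(\rho_0\rho_1)^{1/3}$. The {\it profile} of the configuration is the pair of $2\pi$-periodic $C^6$ functions
\[
u_i=\log\big((\rho_i\circ\varphi)\,\varphi'\big),\qquad i=0,1.
\]
It determines the normalized curves up to translation, because
\begin{equation}\label{eq:recover}
\varphi(x)=\int_0^xe^{-u_0-u_1},\qquad(\gamma_i\circ\varphi)'=e^{u_i}\,{\bf e}(\varphi).
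\end{equation}

We shall also use pairs $u$ which do not come from closed curves. For any periodic pair, define $\varphi$ by~\eqref{eq:recover}, and set
\begin{gather*}
G_j(\xi,\eta)=e^{u_j(\xi)+u_{j+1}(\eta)}\sin\big(\varphi(\eta)-\varphi(\xi)\big),\\
L_j(x,x')=\int_x^{x'}\!\!\int_\xi^{x'}G_j(\xi,\eta)\,d\eta\,d\xi .
\end{gather*}
Complex integrals are taken along straight segments. These functions do not change when both arguments are shifted by $2\pi$, and $G_{j+1}(\eta,\xi)=-G_j(\xi,\eta)$. Hence the action $\sum_jL_j(x_j,x_{j+1})$ is stationary in $x_j$ exactly when
\begin{equation}\label{eq:EL}
\int_{x_{j-1}}^{x_{j+1}}G_j(x_j,\eta)\,d\eta=0 .
\end{equation}
If $u$ is a profile, then $G_j(\xi,\eta)=\det\big((\gamma_j\circ\varphi)'(\xi),(\gamma_{j+1}\circ\varphi)'(\eta)\big)$. So for increasing sequences with short steps, \eqref{eq:EL} is the law~\eqref{eq:law} with $\psi_j=\varphi(x_j)$.

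\section{Analyticity of Integrable Configurations}\label{sec:analytic}

In this section we prove Theorem~\ref{thm:main}. We first construct stationary chains that go once or twice around the boundary (Section~\ref{sec:chains}). Next we compute how the $n$-th Fourier coefficient of their action depends on $u$ (Section~\ref{sec:var}). Integrability makes these coefficients vanish, and this yields a self-improving bound on $\widehat u(n)$ (Section~\ref{sec:proof}).

Let $S$ be either $\R$ or a strip. A periodic pair $u$ is called {\it $M$-admissible on $S$} if it is real on $\R$, of class $C^4$ on $S$, holomorphic inside $S$ when $S$ is a strip, and its derivatives of orders $0,\dots,4$ are bounded by $M$ on $S$. Throughout,
\[
m\in\{1,2\},\qquad t=\pi m/n .
\]
The constants $C$ and $n_0$, and those implied by $O(\cdot)$, depend only on $M$. In particular, they do not depend on the width of the strip. Two cases are treated together:
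\begin{itemize}
\item[(R)] $u$ is $M$-admissible on $\R$, and $\theta$ and all other variables are real;
\item[(C)] $u$ is $M$-admissible on $S(\tau+100/n)$ for some $\tau\ge0$, and $\theta\in S(\tau)$.
\end{itemize}

\subsection{Chains near the Boundary}\label{sec:chains}

Put $\alpha_j=(u_{j+1}'-u_j')/2$, so that $\alpha_{j+1}=-\alpha_j$. Since $e^{u_0+u_1}\varphi'=1$, we have $G_j(x,x+r)=r+\alpha_j(x)r^2+O(r^3)$. Thus for small $s$,
\[
\int_0^sG_j(x,x+r)\,dr=\tfrac12\,y_j(x,s)^2,\qquad y_j(x,s)=s+\tfrac13\alpha_j(x)s^2+O(s^3).
\]
The identity $\varphi(x+r)-\varphi(x)=r\int_0^1\varphi'(x+\lambda r)\,d\lambda$ shows that $G_j(x,x+r)/r$, and hence $y_j(x,s)/s$, is bounded in $C^4$. Equation~\eqref{eq:EL} holds whenever
\begin{equation}\label{eq:Y}
Y_j:=y_j(x_j,x_{j+1}-x_j)=-y_j(x_j,x_{j-1}-x_j).
\end{equation}
By the implicit function theorem, \eqref{eq:Y} defines maps $(x_j,Y_j)\mapsto(x_{j+1},Y_{j+1})$ for small $Y_j$. We call their orbits {\it chains}. Differentiating $L_j$ gives
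\begin{equation}\label{eq:gen}
dL_j(x_j,x_{j+1})=\tfrac12Y_{j+1}^2\,dx_{j+1}-\tfrac12Y_j^2\,dx_j .
\end{equation}

\begin{lemma}\label{lem:chain}
Let $n\ge n_0$, and assume {\rm(R)} or {\rm(C)}. There is a unique chain with $x_0=\theta$, $x_{2n}=\theta+2\pi m$ and $|Y_0-t|\le t^{5/2}$. It satisfies
\begin{equation}\label{eq:mesh}
x_j=\theta+jt+O(t^2),\qquad 0\le j\le2n .
\end{equation}
It is $C^1$ in $\theta$, holomorphic in $\theta$ in case {\rm(C)}, and $C^1$ along any segment of $M$-admissible pairs.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:chain}}]
Consider the two-step map $F(x_0,Y_0)=(x_2,Y_2)$ for $|Y_0|\le3t$, with $x_0\in S(\tau+1/n)$ in case (C). For large $n$ each step has length at most $4t<26/n$, so $u$ is evaluated only where it is admissible. By~\eqref{eq:Y} and $\alpha_{j+1}=-\alpha_j$,
\begin{equation}\label{eq:step}
x_{j+1}=x_j+Y_j-\tfrac13\alpha_j(x_j)Y_j^2+O(Y_j^3),\qquad Y_{j+1}=Y_j+O(Y_j^3).
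\end{equation}
The quadratic terms of two consecutive steps cancel. Hence
\[
F(x,Y)=\big(x+Ya(x,Y),\;Yb(x,Y)\big),
\]
where $a$ and $b$ are bounded in $C^4$, $a=2+O(Y^2)$, and $b=1+b_2(x)Y^2+O(Y^3)$. By~\eqref{eq:gen}, $F$ preserves the form $Y\,dY\wedge dx$. Thus $1=b\det DF=1+4b_2Y^2+O(Y^3)$, and $b_2=0$. Taylor's formula now gives
\begin{equation}\label{eq:normal}
F(x,Y)=\big(x+2Y+Y^3A(x,Y),\;Y+Y^4B(x,Y)\big),
\end{equation}
with $A$ and $B$ bounded in $C^1$.

Let $|Y_0-t|\le t^{5/2}$. Induction on $i\le n$ gives
\begin{equation}\label{eq:orbit}
Y_{2i}=Y_0+O(t^3),\qquad x_{2i}=\theta+2iY_0+O(t^2).
\end{equation}
In particular $\im(x_{2i}-\theta)=O(t^{3/2})$, so the orbit stays in the domain of $F$. The derivatives $\xi_i=\partial x_{2i}/\partial Y_0$ and $\eta_i=\partial Y_{2i}/\partial Y_0$ satisfy
\begin{align*}
\xi_{i+1}&=(1+O(t^3))\,\xi_i+(2+O(t^2))\,\eta_i,\\
\eta_{i+1}&=O(t^4)\,\xi_i+(1+O(t^3))\,\eta_i .
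\end{align*}
By induction $|\xi_i|\le5i$ and $|\eta_i|\le2$, and then $\eta_i=1+O(t^2)$ and $\xi_i=2i+O(t)$. Since $2\pi m=2nt$, the map
\[
Y_0\mapsto Y_0-\frac{x_{2n}-\theta-2\pi m}{2n}
\]
has values $t+O(t^3)$ and derivative $O(t^2)$. It is therefore a contraction of the set $|Y_0-t|\le t^{5/2}$, and its fixed point is $t+O(t^3)$. Now~\eqref{eq:mesh} follows from~\eqref{eq:orbit} and~\eqref{eq:step}. The last assertion follows from the implicit function theorem.
\end{proof}

Denote the action of this chain by
\[
W_{m,n}(\theta;u)=\sum_{j=0}^{2n-1}L_j(x_j,x_{j+1}).
\]
By uniqueness it is $2\pi$-periodic in $\theta$, and cases (R) and (C) give the same function on $\R$.

\begin{lemma}\label{lem:const}
A regular configuration which is integrable near the boundary is rationally integrable. If $u$ is the profile of a rationally integrable configuration, then $W_{1,n}(\cdot\,;u)$ and $W_{2,n}(\cdot\,;u)$ are constant for $n\ge\max(n_0,n_*)$.
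\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:const}}]
For a profile, the real chain of Lemma~\ref{lem:chain} is a piece of a trajectory which returns to its initial point of $\partial K$. If the configuration is integrable near the boundary and $n$ is large, this trajectory lies on an invariant circle. The circle is a graph over $\partial K$, so the trajectory closes up. This proves the first claim.

For the second, take a closed trajectory with $x_0=\theta$, $n$ reflections and winding number $m$. One of its $2n$ steps has length at most $t$, so $0<Y_j\le2t$ for some $j$. By~\eqref{eq:step} and~\eqref{eq:normal}, the trajectory is a chain during the following period, and $Y$ changes along it by $O(t^3)$. Summing the steps as in~\eqref{eq:orbit} gives $Y_j=t+O(t^3)$ for all $j$. The trajectory is therefore the chain of Lemma~\ref{lem:chain}, and $Y_{2n}=Y_0$. By~\eqref{eq:gen}, $\partial_\theta W_{m,n}=\frac12(Y_{2n}^2-Y_0^2)=0$.
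\end{proof}

\subsection{The First Variation of the Action}\label{sec:var}

Let $v$ be a real periodic $C^4$ pair, which in case (C) is a pair of trigonometric polynomials. We take $n_0$ large enough for the constant $2M$, so that $\dot W=\frac d{ds}\big|_{s=0}W_{m,n}(\cdot\,;u+sv)$ is defined. Put $c_1=2\pi$, $c_2=12\pi$, and
\[
E_{m,n}(u,v)=n^2\,\widehat{\dot W}(n)-c_m\big(\widehat v_0(n)+(-1)^m\,\widehat v_1(n)\big).
\]

\begin{lemma}\label{lem:var}
The quantity $E_{m,n}(u,v)$ is linear in $v$. In case {\rm(R)},
\begin{equation}\label{eq:ER}
|E_{m,n}(u,v)|\le\frac Cn\Big(\sum_k|\widehat v(k)|^2\,(1+|k|/n)^4\Big)^{1/2}.
\end{equation}
In case {\rm(C)}, if $v$ has degree at most $n$,
\begin{equation}\label{eq:EC}
|E_{m,n}(u,v)|\le\frac Cn\,e^{-\tau n}\Big(\sum_k|\widehat v(k)|^2\,e^{2\tau|k|}\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:var}}]
The chain is stationary and its ends are fixed, so $\dot W$ is obtained by varying the functions $G_j$ with the vertices held fixed. This gives linearity. The variation of $G_j$ is
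\[
G_j(\xi,\eta)\big(v_j(\xi)+v_{j+1}(\eta)\big)
-e^{u_j(\xi)+u_{j+1}(\eta)}\cos\big(\varphi(\eta)-\varphi(\xi)\big)\int_\xi^\eta(v_0+v_1)\,\varphi' .
\]
Let $V(x)=\sup_{|r|\le2t}(|v|+t|v'|)(x+r)$, where $r$ is real in case (R) and complex in case (C). Since $e^{u_0+u_1}\varphi'=1$, on the $j$-th link this variation equals
\begin{equation}\label{eq:model}
(\eta-\xi)\big(v_j(\xi)+v_{j+1}(\eta)\big)-\int_\xi^\eta(v_0+v_1)
\end{equation}
up to $O(t^2)V(\theta+jt)$. After integration in $\xi$ and $\eta$, the error is $O(t^4)V(\theta+jt)$.

Parametrize the link affinely by $[0,1]$. The double integral of~\eqref{eq:model} is then $(x_{j+1}-x_j)^3$ times a fixed bounded linear functional of the values of $v$ on the link. By~\eqref{eq:mesh}, replacing the link by $[\theta+jt,\theta+(j+1)t]$ changes the first factor by $O(t^4)$ and moves each point by $O(t^2)$. This costs another $O(t^4)V(\theta+jt)$.

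On the latter link, Fubini's theorem shows that the value of $v_j$ at distance $r$ from the left end has weight $\frac12(t-r)^2-r(t-r)$. The value of $v_{j+1}$ at distance $r$ from the right end has the same weight. Since $2nt$ is a period of $v$, we get
\begin{equation}\label{eq:Wdot}
\dot W(\theta)=\sum_{j=0}^{2n-1}\int_{-t}^t\kappa(r)\,v_j(\theta+jt+r)\,dr+O(t^4)\sum_{j=0}^{2n-1}V(\theta+jt),
\end{equation}
where $\kappa(r)=\frac12(t-|r|)(t-3|r|)$. We have $\kappa'(0+)=-2t$, $\kappa'(t)=t$ and $nt=\pi m$, so two integrations by parts give
\[
\int_{-t}^t\kappa(r)\,e^{inr}dr=\frac{2t\,(2+(-1)^m)}{n^2}=\frac{c_m}{n^3}.
\]
Also $e^{injt}=(-1)^{mj}$. Hence the $n$-th Fourier coefficient of the first sum in~\eqref{eq:Wdot} is exactly $c_mn^{-2}\big(\widehat v_0(n)+(-1)^m\widehat v_1(n)\big)$.

We compute the Fourier coefficient of the remainder on the line $\im\theta=-\tau$, with $\tau=0$ in case (R). This gives
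\[
|E_{m,n}(u,v)|\le\frac Cn\,e^{-\tau n}\int_0^{2\pi}V(x-i\tau)\,dx .
\]
In case (R), apply the bound $|w(x+r)|\le|w(x)|+\int_{x-2t}^{x+2t}|w'|$ to $w=v$ and $w=tv'$. The Cauchy--Schwarz inequality and Parseval's identity then give~\eqref{eq:ER}. In case (C), use instead $|w(\theta+r)|\le\sum_{l\ge0}(2t)^l|w^{(l)}(\theta)|/l!$. Each derivative multiplies the $L^2$ norm on a horizontal line by at most $n$, and $2tn\le4\pi$. This gives~\eqref{eq:EC}.
\end{proof}

The next proposition says that a bound on all Fourier coefficients of $u$ implies a better bound on the $n$-th one, with no loss in the exponential rate.

\begin{proposition}\label{prop:improve}
For every $M$ there are $C$ and $n_1$ with the following property. Let $n\ge n_1$ and $\tau\ge0$, and let $u$ be a real periodic pair with
\begin{equation}\label{eq:hyp}
|\widehat u(0)|\le M,\qquad|\widehat u(k)|\le Mk^{-6}e^{-\tau\min(k,n)}\quad(k\ge1).
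\end{equation}
If $W_{1,n}(\cdot\,;u)$ and $W_{2,n}(\cdot\,;u)$ are constant, then $|\widehat u(n)|\le Cn^{-25/4}e^{-\tau n}$.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:improve}}]
Let $\ell=\lfloor n^{21/22}\rfloor$. Write $u=u^{\rm I}+u^{\rm II}+u^{\rm III}$, where the three terms contain the frequencies $|k|\le\ell$, $\ell<|k|\le n$ and $|k|>n$, respectively. Join $0$ to $u$ by the three segments
\[
s\,u^{\rm I},\qquad u^{\rm I}+s\,u^{\rm II},\qquad u^{\rm I}+u^{\rm II}+s\,u^{\rm III}\qquad(0\le s\le1).
\]
By~\eqref{eq:hyp} and the convergence of $\sum k^{4-6}$, the pairs on these segments are admissible on
\[
S(\tau+1/\ell+100/n),\qquad S(\tau+100/n),\qquad\R,
\]
respectively, with a constant depending only on $M$. On the first segment we apply~\eqref{eq:EC} with $\tau+1/\ell$ in place of $\tau$, on the second~\eqref{eq:EC}, and on the third~\eqref{eq:ER}. The resulting bounds for $|E_{m,n}|$ are
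\[
Ce^{-\tau n}e^{-n/\ell},\qquad Ce^{-\tau n}n^{-1}\ell^{-11/2},\qquad Ce^{-\tau n}n^{-13/2}.
\]
Each of them is $O(n^{-25/4}e^{-\tau n})$.

The function $W_{m,n}$ is constant in $\theta$ at both ends of the path: at $0$ by translation invariance, and at $u$ by hypothesis. Integrating the definition of $E_{m,n}$ along the path therefore gives
\[
|\widehat u_0(n)+(-1)^m\,\widehat u_1(n)|\le Cn^{-25/4}e^{-\tau n}.
\]
It remains to add and subtract the cases $m=1$ and $m=2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
For a positive integer $M$, let ${\cal I}_M$ be the set of profiles $u$ of rationally integrable configurations with $n_*\le M$, $|\widehat u(0)|\le M$, and $k^6|\widehat u(k)|\le M/4$ for $k\ge1$. Since profiles are of class $C^6$, the profile of every configuration in the theorem lies in some ${\cal I}_M$. Fix $M$.

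\smallskip
{\it Analyticity.} Choose $n_2$ so large that Lemma~\ref{lem:const} and Proposition~\ref{prop:improve} apply to all $u\in{\cal I}_M$ for $n\ge n_2$, and that the constant of the proposition satisfies $Cn_2^{-1/4}\le M/2$. Put $\sigma_0=(\log2)/n_2$. Given $u\in{\cal I}_M$ and an integer $\Lambda\ge1$, consider
\[
N(\sigma)=\sup_{k\ge1}\,k^6e^{\sigma\min(k,\Lambda)}|\widehat u(k)|,\qquad0\le\sigma\le\sigma_0 .
\]
Because of the truncation at $\Lambda$, this function is finite and continuous. Also $N(0)\le M/4$.

We claim that $N(\sigma)\le M$ implies $N(\sigma)\le M/2$. The terms with $k<n_2$ are at most $e^{\sigma_0n_2}M/4=M/2$. For $n\ge n_2$, put $\tau=\sigma\min(n,\Lambda)/n$. The function $k\mapsto\sigma\min(k,\Lambda)$ is concave, non-decreasing, and zero at $0$, so it is at least $\tau\min(k,n)$. Thus~\eqref{eq:hyp} holds, and by Proposition~\ref{prop:improve} the $n$-th term is at most $Cn^{-1/4}\le M/2$. This proves the claim.

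By continuity, $N(\sigma_0)\le M/2$. Since $\sigma_0$ does not depend on $\Lambda$, we may let $\Lambda\to\infty$ and obtain
\begin{equation}\label{eq:decay}
|\widehat u(k)|\le Mk^{-6}e^{-\sigma_0k}\qquad(k\ge1,\ u\in{\cal I}_M).
\end{equation}
So $u$ is real-analytic, and by~\eqref{eq:recover} so are $\partial K$ and $\partial T$.

\smallskip
{\it Finite-dimensionality.} Let $u$ and $u+v$ belong to ${\cal I}_M$, and put
\[
\|v\|_*=\max\Big(|\widehat v(0)|,\ \sup_{k\ge1}k^6|\widehat v(k)|\Big).
\]
By~\eqref{eq:decay}, the pairs $u+sv$, $0\le s\le1$, are admissible on $S(\sigma_0)$ with a constant depending only on $M$. Let $n\ge n_2$ be large, with $\ell=\lfloor n^{21/22}\rfloor$ and $1/\ell+100/n\le\sigma_0$. We apply~\eqref{eq:EC} with $\tau=1/\ell$ to the frequencies $|k|\le\ell$ of $v$, and~\eqref{eq:ER} to the remaining ones. By linearity,
\[
|E_{m,n}(u+sv,v)|\le C\big(e^{-n/\ell}+n^{-1}\ell^{-11/2}\big)\|v\|_*\le Cn^{-25/4}\|v\|_* .
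\]
The functions $W_{m,n}$ are constant in $\theta$ for $s=0$ and $s=1$. Integrating in $s$, and using both values of $m$, we find $n^6|\widehat v(n)|\le Cn^{-1/4}\|v\|_*$. For all $n$ from some $n_3=n_3(M)$ on, the right-hand side is at most $\frac12\|v\|_*$. Therefore
\[
\|v\|_*\le n_3^6\max_{0\le k<n_3}|\widehat v(k)| .
\]
Thus an element of ${\cal I}_M$ is a Lipschitz function, in the uniform norm, of its first $n_3$ Fourier coefficients. By~\eqref{eq:recover}, the configuration is in turn a Lipschitz function, on bounded sets, of its profile, two translation vectors and the dilation factor of $K$. Taking the union over $M$, and over integer bounds for these additional parameters, completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:generic}}]
The first assertion is immediate. By Theorem~\ref{thm:main}, the support functions of exceptional bodies are covered by countably many compact sets $Z\subset C^0(S^1)$ of finite Hausdorff dimension. Each $Z\cap E$ is closed in $E$. If it had an interior point, then $Z$ would contain open pieces of affine subspaces of arbitrarily large dimension, which is impossible.
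\end{proof}

Finally, we justify Remark~\ref{rmk:sym}. The profile of a symmetric configuration is $\pi$-periodic, so its odd Fourier coefficients vanish, and the proof of Theorem~\ref{thm:main} needs only even $n$. For such $n$, a closed trajectory with $n/2$ reflections and winding number one, traversed twice, has $n$ reflections and winding number two.

\section{Dual Caustics near Rotation Number One Half}\label{sec:dual}

In this section we prove Theorem~\ref{thm:dual}. As in the Euclidean argument of~\cite{AB}, the caustics collapse to a segment. For a general norm this shows only that $K$ is a string construction over a segment. The additional information comes from the dual caustics, which give $K$ a projective symmetry of infinite order.

We use two known facts about symmetric configurations. If $C$ is a convex caustic in $K$, then the $h_T$-perimeter of the convex hull of $C$ and $q$ is the same for all $q\in\partial K$ (Lemma~3.6 in~\cite{GT}). Dual caustics have the same rotation number~\cite{AFOR}.

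\begin{proof}[{\bf Proof of Theorem~\ref{thm:dual}}]
Passing to a subsequence, let the dual pairs $(C_k,C_k')$ converge to $(C,C')$ in the Hausdorff metric. At a reflection point $q$, a trajectory tangent to $C_k$ turns by $\pi$ minus the angle under which $C_k$ is seen from $q$. If $C$ had interior points, these angles would be bounded from below, and the rotation numbers could not tend to $1/2$. So $C=[e_1,e_2]$, possibly with $e_1=e_2$.

By the first fact above, $h_T(q-e_1)+h_T(q-e_2)$ is constant on $\partial K$. The norm $h_T$ is strictly convex, so this convex function attains its minimum exactly on $C$. Hence $K$ is one of its sublevel sets, $C\subset{\rm int}\,K$, and $K$ is symmetric about the midpoint of $C$. Thus $C=[-e,e]$. In the same way $C'=[-f,f]\subset{\rm int}\,T$. If $e=0$ or $f=0$, then one body is a ball of the norm defined by the other, and $T$ is a dilate of $K^\circ$. Assume from now on that $e\ne0$ and $f\ne0$.

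For $q\in\partial K$, let $p=p(q)$ be the point of $\partial T$ whose outer normal points along $q-e$. This defines a $C^1$ bijection $\partial K\to\partial T$. The line through $q$ and $e$ is a limit of supporting lines of $C_k$ parallel to it. By duality, the line $p+\R\,n_K(q)$ supports $C'$. That is,
\begin{equation}\label{eq:sign}
p-\varepsilon f\ \parallel\ n_K(q)\qquad\text{for some }\varepsilon\in\{1,-1\}.
\end{equation}
On an arc where~\eqref{eq:sign} holds with a fixed $\varepsilon$, the function $\iprod{q-e}{p-\varepsilon f}$ is constant, because $dq\perp p-\varepsilon f$ and $dp\perp q-e$.

We claim that one sign works on all of $\partial K$. The sign can change only at a point where both signs work, and there $p$, $f$ and $n_K(q)$ are parallel. There are at most two such points, and the claim is clear if there are fewer. If there are two, they have the form $\pm q_0$, and $p(\pm q_0)=\pm p_0$ with $f=bp_0$. Both $q_0-e$ and $q_0+e$ are parallel to $n_T(p_0)$, so $e=aq_0$ and $\iprod{q_0}{p_0}\ne0$. Comparing the values of the constant function at the ends of either arc gives
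\[
(1-a)(1-\varepsilon b)=(1+a)(1+\varepsilon b).
\]
So $\varepsilon=-a/b$ on both arcs, which proves the claim.

Replacing $f$ by $-f$ if necessary, we obtain a constant $\lambda>0$ such that
\begin{equation}\label{eq:polar}
h_T(q-e)-\iprod f{q-e}=\lambda\quad\text{on }\partial K,\qquad\text{that is,}\qquad K-e=\lambda\,(T-f)^\circ .
\end{equation}
Since $h_T$ is even, \eqref{eq:polar} shows that the other end of the chord from $q$ through $e$ is
\[
\iota(q)=e-\frac{q-e}{1+2\iprod f{q-e}/\lambda}.
\]
Now write $e=aq_0$ with $q_0\in\partial K$ and $0<a<1$. The equation $\iota(q_0)=-q_0$ gives $2\iprod f{q_0}/\lambda=-2a/(1-a^2)\ne0$. We may therefore choose linear coordinates $(x,y)$ in which $q_0=(1,0)$ and $f$ annihilates the $y$-axis. In these coordinates the map $\Pi=-\iota$, which preserves $\partial K$, is
\[
\Pi(x,y)=\frac{\big((1+a^2)x-2a,\ (1-a^2)y\big)}{1+a^2-2ax}.
\]

The rest is the classical argument for a curve with a hyperbolic projective symmetry. The map $\Pi$ preserves $y^2/(1-x^2)$, and the orbit of every point of $\partial K$ with $x\ne\pm1$ converges to $(-1,0)$. Following one such orbit, we see that the tangent to $\partial K$ at $(-1,0)$ is vertical. As $\partial K$ is of class $C^2$ with positive curvature, $y^2/(1-x^2)$ has a limit along $\partial K$ at this point, namely the radius of curvature $R$. By invariance, $y^2=R(1-x^2)$ at all points of $\partial K$ with $x\ne\pm1$, and by continuity on all of $\partial K$. So $K$ is an ellipse, and by~\eqref{eq:polar} so is $T$.
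\end{proof}

\end{document}
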